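# Doubly periodic Scherk surfaces and translation-invariant helicoids of every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every genus $g$ and every angle $\theta\in(0,\pi)$ we construct an embedded doubly periodic minimal surface of quotient genus $g$ whose two top ends make the angle $\theta$ with its two bottom ends. For fixed $g$ these surfaces form a path-connected family. As $\theta\to0$ they converge, along subsequences and without losing handles, to embedded translation-invariant helicoids of quotient genus $g$. This carries out in every genus a program proposed by Weber and Wolf.

## 1. Introduction

### Previous results

Scherk's doubly periodic minimal surfaces form a family parametrized by the angle between their top and bottom ends. As the angle tends to zero they converge, after rescaling, to the helicoid.

Karcher added one handle to the right-angled surface. Hoffman, Karcher and Wei [HKW] constructed an embedded translation-invariant helicoid with one handle per period. Baginski–Ramos Batista [BR] and Douglas [D] sheared Karcher's surface and obtained that helicoid as a limit. Screw-motion-invariant and non-periodic helicoids of genus one were constructed in [WHW] and [HW].

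In higher genus the following was known.

* Weber and Wolf [WW] constructed Scherk surfaces of every genus with *orthogonal* ends. They proposed shearing them so as to reach a translation-invariant genus-$g$ helicoid.
* Traizet and Weber [TW] constructed screw-motion-invariant helicoids of every genus near a degenerate limit, with twist angle close to $\pi$. The translation-invariant case has twist angle $2\pi$.
* Hoffman, Traizet and White [HTW] constructed helicoids of every genus in $\mathbb S^2\times\mathbb R$, both periodic and non-periodic, and *non-periodic* helicoids of every genus in $\mathbb R^3$. Their theorem fixing the genus of the Euclidean limit concerns the non-periodic case.

To my knowledge, for $g\ge2$ neither the sheared surfaces nor the translation-invariant helicoids were known to exist.

### New results

Write $\mathbb R^3=\mathbb C\times\mathbb R$. For $0<\theta<\pi$ put
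$$\omega_\pm=2\pi i\,e^{\pm i\theta/2},\qquad \Lambda_\theta=\mathbb Z\omega_++\mathbb Z\omega_- .$$
Up to similarity, these are all the rhombic lattices.

**Theorem A.** *For every $g\ge1$ there is a path-connected family $\mathcal S_g$ of connected, properly embedded minimal surfaces in $\mathbb R^3$ with the following properties.*

1. *The translation group of each $M\in\mathcal S_g$ is $\Lambda_\theta$, where $\theta=\theta(M)\in(0,\pi)$. The quotient $M/\Lambda_\theta$ has genus $g$ and four ends, asymptotic to vertical flat half-cylinders. The two top ends are parallel to $\omega_+$ and the two bottom ends to $\omega_-$.*
2. *The map $\theta:\mathcal S_g\to(0,\pi)$ is proper and surjective.*
3. *Some member with $\theta=\pi/2$ has two orthogonal vertical planes of symmetry.*

**Theorem B.** *Let $M_n\in\mathcal S_g$ with $\theta(M_n)\to0$ or $\pi$. After dilations, a subsequence converges smoothly and with multiplicity one to a properly embedded minimal surface $H$ with infinite cyclic translation group. The quotient of $H$ has genus exactly $g$ and two ends, which together are asymptotic to one full turn of a helicoid. The surface $H$ contains the axis of this helicoid and, in each period, two parallel lines orthogonal to the axis.*

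*In particular, embedded translation-invariant helicoids of every genus exist.*

The case $\theta=\pi/2$ of Theorem A is the theorem of [WW], which we do not use. We make no claim of uniqueness.

The proof has two parts. Sections 3 and 4 show that embedded solutions of the period problem cannot lose handles. Section 5 shows that the problem has odd degree at $\theta=\pi/2$, by deforming it to an algebraic problem whose only solution is a pair of Legendre polynomials.

Counting mod 2, and excluding escaping necks by an unbalanced force, are ideas from [HTW]. Proving properness by classifying blow-up limits follows the tradition of [PRT].

### Standard facts used

**(F1)** A complete, connected, injectively immersed minimal surface of bounded curvature in $\mathbb R^3$ is proper [Ro]. Two disjoint properly immersed minimal surfaces in $\mathbb R^3$ are planes [HM].

**(F2)** Let $\Gamma\subset\mathbb C$ be a discrete subgroup, and let $S$ be a connected, nonflat, properly embedded minimal surface of finite total curvature in $(\mathbb C/\Gamma)\times\mathbb R$. Then one of the following holds:

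* all ends of $S$ are *Scherk ends*, that is, asymptotic to flat half-cylinders;
* all ends are planar, catenoidal or helicoidal, with parallel limit normals.

If $\Gamma$ has rank two, the first alternative holds. This is classical for $\Gamma=0$; otherwise see [MR1, MR3].

**(F3)** Two disjoint properly immersed minimal surfaces with compact boundary in a complete flat 3-manifold are at positive distance [MR2].

**(F4)** A complete connected minimal surface in $\mathbb R^3$ with finite total curvature and exactly two ends, both embedded, is a catenoid [S]. A complete, two-sided, stable minimal surface in a flat 3-manifold is flat [FS].

## 2. The period problem

Write $\zeta=t+is$. Given a meromorphic function $R(\zeta)$, consider on the double cover $G^2=R$ the multivalued map
$$f=(X,t),\qquad dX=\tfrac12\big(G\,d\zeta-\overline{G^{-1}d\zeta}\,\big).$$
If $G=e^{u+i\varphi}$, then
$$X_t=e^{i\varphi}\sinh u,\qquad X_s=ie^{i\varphi}\cosh u. \tag{1}$$
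Thus $f$ is a conformal minimal immersion with metric $\cosh^2u\,|d\zeta|^2$ and normal $(e^{i\varphi}\operatorname{sech}u,-\tanh u)$. It is regular over simple zeros and poles of $R$. Over multiple ones it has complete ends with vertical limit normal. For $G\neq0,\infty$, the normals at $(\zeta,G)$ and $(\zeta,-G)$ are parallel exactly when $|G|=1$.

Fix $g\geq1$ and put $\varepsilon_j=(-1)^{g-j}$. The parameters are
$$0=t_0<t_1<\dots<t_g,\qquad \tau_1,\dots,\tau_g\in\mathbb R,\qquad 0<\sigma<2\pi .$$
Set $s_j=\tau_1+\dots+\tau_j$. The *marked points* are
$$p_0=0,\qquad p_j=t_j+is_j,\qquad p_{-j}=-\bar p_j,\qquad v=i\sigma .$$
Define
$$R(\zeta)=\frac1{\sinh\frac{\zeta-v}2}\prod_{j=-g}^g\Big(\sinh\frac{\zeta-p_j}2\Big)^{\varepsilon_j}.$$
This is a rational function of $e^\zeta$ of degree $g+1$. It is real on the imaginary axis, and
$$R(\pm\infty)=e^{\pm i\theta},\qquad \theta:=\frac\sigma2-\sum_{j=1}^g\varepsilon_js_j .$$
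The double cover $\Sigma$ of $\mathbb C/2\pi i\mathbb Z$ has genus $g$ and four ends.

Call the strip $t_{j-1}\le t\le t_j$ in $\mathbb C$ *level $j$*. Call it *odd* or *even* according to the parity of $g-j+1$, the number of marked points above it. On level $j$ choose a branch of $G$ depending continuously on the parameters, and a primitive $X_j$ of $dX$. Put
$$F_j=X_j(p_j)-X_j(p_{j-1}),\qquad F=(F_1,\dots,F_g)\in\mathbb C^g .$$
Integrating along the segment from $p_{j-1}$ to $p_j$ shows that $F$ is real analytic.

Since $R$ is $2\pi$-periodic in $s$ and in each $s_k$, the branches of $G$ are $4\pi$-periodic in these variables. On an odd level $G(\zeta+2\pi i)=-G(\zeta)$, so $X_j$ is $4\pi i$-periodic there. We may therefore take $\tau_j\in\mathbb R/4\pi\mathbb Z$ on odd levels, keeping $\tau_j\in\mathbb R$ on even levels. Let $\mathcal P$ be the resulting $(2g+1)$-manifold. Then $F$ is defined on $\mathcal P$, and $\theta:\mathcal P\to\mathbb R/4\pi\mathbb Z$ is a submersion.

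**Lemma 1.** *Suppose $F=0$ and $\theta\in(0,\pi)$. Normalized by $f(p_0)=0$, the map $f$ is a proper minimal immersion $\Sigma\to(\mathbb C/\Lambda_\theta)\times\mathbb R$ with ends as in Theorem A. Moreover $X(p_j)\in\Lambda_\theta$ and $X(v)\in\frac12\Lambda_\theta$.*

*Proof.* Let $\Gamma$ be the polygonal line through $p_0,\dots,p_g$, continued by a ray parallel to the real axis. Let $\Omega$ be the part of $\{t>0\}$ between $\Gamma$ and $\Gamma+2\pi i$. Choose $G$ and $X$ on $\Omega$ with $X(p_0)=0$. Then $X(p_j)=0$ for all $j\ge0$.

On each edge of $\Gamma$ we have $dX(\zeta+2\pi i)=\pm dX(\zeta)$. Hence $\omega=X(p_j+2\pi i)$ is independent of $j$, and
$$X(\zeta+2\pi i)=\omega\pm X(\zeta), \tag{2}$$
with the minus sign exactly on odd levels. Letting $t\to\infty$ gives $\omega=2\pi iG(+\infty)=\pm\omega_+$.

The function $R$ has opposite signs on the segments $(0,i\sigma)$ and $(i\sigma,2\pi i)$. By (1), their images are straight segments with nonzero displacement vectors $\alpha$ and $\beta$, one real and one imaginary. So $\alpha+\beta=\pm\omega_+$ and $\alpha-\beta=\pm\omega_-$.

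Extend $X$ to the mirror image of $\Omega$ by Schwarz reflection across $(0,i\sigma)$. Across $(i\sigma,2\pi i)$ the two branches are related by $X\mapsto2\alpha-X$. All gluing maps therefore have the form $X\mapsto\pm X+\lambda$ with $\lambda\in\Lambda_\theta$. Also $X(v)=\alpha\in\frac12\Lambda_\theta$.

Finally, on each end
$$X=iG(\pm\infty)s+\text{const}+O(e^{-|t|}), \tag{3}$$
together with derivatives. ∎

The involution $G\mapsto-G$ acts by $(X,t)\mapsto(-X,t)$. Define
$$Z=\{F=0,\ \ 0<\theta<\pi,\ \ f\text{ is an embedding}\}\subset\mathcal P.$$

This set is open in $F^{-1}(0)$. Indeed, for an embedded solution the two top asymptotic cylinders are distinct by (F3), and so are the two bottom ones. The expansion (3) is locally uniform in the parameters, and embeddedness of a compact piece is an open condition.

## 3. Degenerations

In this section and the next we fix a sequence in $Z$ and pass to subsequences freely.

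Apply Gromov compactness [MS, Chapter 5] to the rational maps $R_n$, with the two ends of the cylinder as distinguished points. The limit is a stable map of total degree $g+1$, defined and continuous on a finite tree of spheres.

Each sphere is described by a *frame* $\zeta=c_n+r_n\xi$ with $r_n>0$. In this frame $R_n$ converges, away from finitely many points, to a rational map $R_\infty$. There are two kinds of frames.

* Spheres on the chain joining the two ends have *cylindrical* frames. Here $r_n=1$ and $\xi\in\mathbb C/2\pi i\mathbb Z$.
* The other spheres have *planar* frames. Here $r_n\to0$ and $\xi\in\mathbb C$, and $\xi=\infty$ is the node leading towards the chain.

A *bubble* is a sphere on which $R_\infty$ is nonconstant. For a bubble, let $S$ be a component of the double cover $G^2=R_\infty$ of the $\xi$-domain, with the points over multiple zeros and poles removed. It carries a complete nonflat minimal immersion $f_\infty$, possibly multivalued. Its Weierstrass data are meromorphic at the punctures, so it has finite total curvature and bounded curvature.

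Off a finite set $E\subset S$, the map $f_\infty$ is the smooth limit of translates of $f_n/r_n$. We may assume that $\Lambda_{\theta_n}/r_n$ converges to a closed subgroup $\Lambda_\infty\subset\mathbb C$. This subgroup contains the periods of $f_\infty$.

**Lemma 2.** *The group $\Lambda_\infty$ is discrete, and $f_\infty:S\to(\mathbb C/\Lambda_\infty)\times\mathbb R$ is a proper embedding. Its periods generate $\Lambda_\infty$.*

*Proof.* No two sheets of $f_\infty$, or of its $\Lambda_\infty$-translates, meet transversally, because such an intersection would persist for $f_n$.

If $\Lambda_\infty$ is not discrete, it contains a line $\mathbb Re$. The Gauss map omits only finitely many values, so there is a point of $S\setminus E$ where $e$ is tangent and the curvature is nonzero. Near it, write the surface as the graph of a function $\psi$ over the tangent plane. Then $\partial_e\psi$ has a regular zero. Hence so does $\psi(\cdot+he)-\psi$ for small $h\neq0$. This is a forbidden transversal intersection, so $\Lambda_\infty$ is discrete.

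Distinct minimal sheets that touch also cross transversally nearby. Hence $f_\infty$ is a covering of an injectively immersed surface. Its degree is finite because the total curvature is finite and nonzero.

Suppose the degree exceeds one. Over compact parts of the image away from $f_\infty(E)$, the embeddings $f_n$ then give at least two disjoint graphs. By Harnack's inequality, the normalized distance between the outermost graphs converges to a positive Jacobi function on $S$ minus a finite set. Points have zero capacity, so $S$ is stable. This contradicts (F4).

So $f_\infty$ is injective. By (F1), its full lift to $\mathbb R^3$ is proper and connected. Connectedness means that the periods generate $\Lambda_\infty$. ∎

**Lemma 3.** *On every bubble, $R_\infty$ has only simple zeros and poles, and $|R_\infty|=1$ at the ends of the $\xi$-domain. If there is a cylindrical bubble, then $\lim\theta_n\in(0,\pi)$.*

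*Proof.* Consider a cylindrical bubble. Discreteness of $\Lambda_\infty$ gives $\lim\theta_n\in(0,\pi)$, so $\Lambda_\infty$ has rank two. By properness the height is unbounded on every end, which excludes multiple zeros and poles.

The ends are Scherk ends of unbounded height, so their normals are not vertical. Thus $R_\infty(\pm\infty)\ne0,\infty$. It follows that $R_\infty$ has a simple zero, so $S$ is the whole double cover. The two top ends are disjoint, hence parallel, and so $|R_\infty(+\infty)|=1$. The same holds at $-\infty$.

Now consider a planar bubble. An end over $\xi=\infty$ has metric at least $|d\xi|^2$, so it is not a Scherk end. The second alternative of (F2) therefore holds. At a planar, catenoidal or helicoidal end with vertical normal, the height differential has at most a simple pole. Since $d\xi$ has a pole of higher order, the common direction of the limit normals is not vertical.

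Hence there are no multiple zeros or poles, and $R_\infty(\infty)\neq0,\infty$. Again $S$ is the whole double cover. Its two ends are parallel, so $|R_\infty(\infty)|=1$. ∎

A maximal subtree on which the limit map is constant either contains an end of the original cylinder or meets a bubble at an end of its $\xi$-domain. So the limit map has modulus one on all constant spheres and at all nodes.

Consequently the marked points correspond bijectively to the zeros and poles on the bubbles. Call the bubble containing $v$ the *core*, and call the other bubbles *necks*.

**Lemma 4.**

1. *No sphere is attached to a bubble at a finite point of its $\xi$-domain.*
2. *Each neck is planar, has $\Lambda_\infty=0$, and is a catenoid. It has one zero and one pole.*
3. *The core contains $p_0$ and has $\Lambda_\infty\ne0$.*

*Proof.* (1) Suppose a subtree is attached at $\xi_0$. By stability it contains a bubble, and hence a marked point $p$.

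Outside fixed small disks about the marked points, each taken in its own frame, $|R_n|$ is bounded above and below. Inside these disks, $\cosh u$ has a uniformly controlled inverse square root singularity. So the segment from $p$ to a point of $|\xi-\xi_0|=\eta$ has induced length $O(\eta)+o(1)$, at the scale of the given bubble.

The two lifts of this segment meet at $p$. Letting $n\to\infty$ and then $\eta\to0$, we find that the two points of $S$ over $\xi_0$ have the same image. This contradicts Lemma 2.

(2) Translate so that one marked point of the neck is at the origin. By Lemma 1, $X\in\Lambda_\infty$ at all its marked points. The monodromy of $X$ is generated by maps $X\mapsto2\lambda-X$ with $\lambda\in\Lambda_\infty$, together with one translation $\lambda_0$ in the cylindrical case.

In the cylindrical case, Lemma 2 gives $\Lambda_\infty=2\Lambda_\infty+\mathbb Z\lambda_0$, which is impossible in rank two. In the planar case it gives $\Lambda_\infty=2\Lambda_\infty$, so $\Lambda_\infty=0$. Now apply (F4).

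(3) We may center the frame of the core at $v$. Its marked points then form a set invariant under $\zeta\mapsto-\bar\zeta$. This set has even cardinality, so it contains the other fixed marked point $p_0$.

The points $p_0$ and $v$ have the same height, and $2(X(v)-X(p_0))\in\Lambda_\infty$. If $\Lambda_\infty=0$, they would have the same image. ∎

## 4. Handles do not escape

**Proposition 5.** *There are no necks. Thus the core contains all $2g+2$ marked points.*

The idea is that all necks push the lowest upper neck in the same direction. The core can balance this force only if the necks are extremely small. In that case the two upper ends of the core are asymptotic to each other, which (F3) forbids.

*Proof.* Suppose there are necks. Center the core at $p_0=0$, rescale $\zeta$ and $X$ so that the core has scale one, and drop the index $n$.

The cylinder is now $\mathbb C/iL\mathbb Z$, where $L=2\pi$ if the core is cylindrical and $L\to\infty$ otherwise. Put $\kappa=\pi/L$. Let $\Lambda$ be the rescaled lattice, and let $\gamma=e^{i\theta/2}$, so that $\omega_+=iL\gamma$. Constants are independent of $n$.

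Write the zero and the pole of a neck as $m+\delta$ and $m-\delta$. By Lemma 4(1), $\operatorname{dist}(m,0)\to\infty$, and $|\delta|$ is negligible compared with the distance from $m$ to any other neck. Also $\delta\to0$, because the limit lattice is zero at scale $|\delta|$ and nonzero at scale one.

**Step 1: the necks line up.** Let $e$ be a unit vector along the longer diagonal of the rhombus spanned by $\omega_\pm$. Then $\Lambda\cdot e=a\mathbb Z$, where $a=|\omega_+\cdot e|\ge L/\sqrt2$. Consequently, for large $n$,
$$\pm i\gamma s+\eta\in\Lambda,\quad |s|\le L/2,\quad \eta=o(L)\quad\Longrightarrow\quad|s|\le\sqrt2\,|\eta|. \tag{4}$$
Indeed, the $e$-component of this lattice vector has modulus less than $a$, so it vanishes.

Let $m,m'$ be two distinct points among $0$ and the neck centers in $\{t\geq0\}$. Represent their difference with $|\operatorname{Im}(m-m')|\le L/2$. We claim that
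$$\operatorname{Im}(m-m')=o(|m-m'|). \tag{5}$$
This is trivial if $|m-m'|/L\to\infty$, so assume $|m-m'|=O(L)$.

Surround the planar bubbles by disjoint disks whose radii are large compared with their scales and small compared with their separations. Outside the disks, $G=\pm\gamma+o(1)$. If the core is cylindrical, this holds where $t\to+\infty$, which is where both points then lie.

Join marked points of the two bubbles by the straight segment, with detours around the other disks. By (1), the change of $X$ is
$$\pm i\gamma\operatorname{Im}(m-m')+o(|m-m'|).$$
It belongs to $\Lambda$, so (4) gives (5).

**Step 2: the equation at a neck.** On $U=\{|\zeta-m|\le2|\delta|\}$ write
$$R=e^{2h}\,\frac{\zeta-m-\delta}{\zeta-m+\delta}.$$
Here $h$ is holomorphic, and both $\operatorname{Re}h$ and the oscillation $\operatorname{osc}_Uh$ tend to zero. Then
$$\oint_{\partial U}G^{\pm1}d\zeta=\mp2\pi i\,\delta\,e^{\pm h(m)}\big(1+O(\operatorname{osc}_Uh)\big).$$
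The period of $X$ around $\partial U$ lies in $\Lambda$ and tends to zero, so it vanishes. Hence
$$(\delta/\bar\delta)\,e^{2\operatorname{Re}h(m)}=1+O(\operatorname{osc}_Uh).$$
It follows that
$$\delta/\bar\delta\to1,\qquad |\operatorname{Re}h(m)|\le C\operatorname{osc}_Uh. \tag{6}$$

By (5), the necks in $\{t>0\}$ occupy disjoint height intervals above the marked points of the core. Zeros and poles alternate in height, and the highest marked point is a zero. So in each of these necks the zero lies above the pole.

Number these necks $1,\dots,N$ from the lowest to the highest. We have shown that
$$\delta_k=|\delta_k|(1+o(1)).$$
The remaining necks are their mirror images.

**Step 3: the lowest neck.** Write $m_1=\rho+iq$ with $|q|\le L/2$. Then $\rho\to\infty$ and $q=o(\rho)$. Put $d_k=\operatorname{Re}m_k-\rho$ and
$$J=|\delta_1|\Big(\kappa+\frac1\rho\Big)+\sum_{k>1}|\delta_k|\Big(\kappa+\frac1{d_k}\Big).$$
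We show that
$$J\le C(1+|q|)/\rho^2. \tag{7}$$

Let $\varepsilon_p=\pm1$ be the order of $R$ at the marked point $p$. Then
$$\frac{R(\zeta)}{\gamma^2}=\prod_p\big(1-e^{-2\kappa(\zeta-p)}\big)^{\varepsilon_p}=\exp\Big(H_0+\sum_{k=1}^N(H_k+H_k^*)\Big).$$
Here $H_0$ comes from the core, $H_k$ from neck $k$, and $H_k^*$ from its mirror image.

The logarithmic derivative of $1-e^{-2\kappa\zeta}$ is $K(\zeta)=\kappa(\coth\kappa\zeta-1)$. It is $iL$-periodic and real on the real axis, and it satisfies
$$|K'(\zeta)|\le t^{-2},\qquad |K(\zeta)|\le t^{-1}\ \ (t>0),\qquad K(-\zeta)=-K(\zeta)-2\kappa .$$

Over the core, $\sum\varepsilon_p=0$. The sum $\sum\varepsilon_pp$ is bounded, and purely imaginary by symmetry. For $t\ge T_0$, with $T_0$ fixed and large, Taylor's formula gives $H_0=-(\sum\varepsilon_pp)K+O(t^{-2})$. Therefore
$$|H_0|\le \frac Ct,\qquad |H_0'|\le \frac C{t^2},\qquad |\operatorname{Re}H_0|\le C\,\frac{1+|s|}{t^2}. \tag{8}$$

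The other terms are
$$H_k=-\int_{-\delta_k}^{\delta_k}K(\zeta-m_k-z)\,dz,\qquad H_k^*=\int_{-\bar\delta_k}^{\bar\delta_k}K(\zeta+\bar m_k+z)\,dz .$$
For $k>1$ we have $|\delta_1|+|\delta_k|=o(d_k)$. Using this, (5), and the bounds on $K$, we obtain uniformly on the disk $U$ about $m_1$:
$$\begin{aligned}
H_k&=2|\delta_k|\,\kappa\,(\coth\kappa d_k+1)+o(J)&&(k>1),\\
H_k^*&=2|\delta_k|\,\kappa\,(\coth\kappa(2\rho+d_k)-1)+o(J)&&(k\ge1),\\
H_1-\log\frac{\zeta-m_1-\delta_1}{\zeta-m_1+\delta_1}&=2|\delta_1|\,\kappa+o(J).
\end{aligned}$$
The main terms on the right are positive constants. Their sum is at least $J/2$, because $\kappa\coth\kappa x\ge\frac12(\kappa+1/x)$ for $x>0$.

Also $\operatorname{osc}_UH_0=O(|\delta_1|/\rho^2)=o(J)$. Thus $\operatorname{osc}_Uh=o(J)$, and (6) gives
$$o(J)=2\operatorname{Re}h(m_1)\ge\operatorname{Re}H_0(m_1)+J/2+o(J).$$
With (8), this proves (7).

**Step 4: the contradiction.** By (7),
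$$|\delta_1|\le\rho J\le C(1+|q|)/\rho\to0.$$
On the strip $T_0\le t\le\rho-2|\delta_1|$ we have
$$\sum_{k\geq1}\big(|H_k|+|H_k^*|\big)\le C\Big(J+\frac{|\delta_1|}{\rho-t}\Big).$$
The right side is bounded. Its integral in $t$ is at most
$$C\big(\rho J+|\delta_1|\log(\rho/|\delta_1|)\big)=o(1+|q|).$$

In particular $u$ is bounded on the strip, so $|X_t|\le C|u|$. Consider a segment in the strip with $s$ constant and $t\ge T\ge T_0$. By (8), the change of $X$ along it satisfies
$$|\Delta X|\le C(1+|s|)/T+o(1+|q|). \tag{9}$$

We first deduce that $q$ is bounded. This is clear if $L=2\pi$. If $L\to\infty$, travel from $p_0$ through the points
$$T_0,\qquad \rho/2,\qquad \rho/2+iq,\qquad m_1-2|\delta_1|$$
to a marked point of the first neck. On $t=\rho/2$ we have $G=\pm\gamma+o(1)$. By (9), the total change of $X$ is $\pm i\gamma q+O(1)+o(|q|)$. It lies in $\Lambda$, so (4) gives $q=O(1)$.

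Let $q\to q_\infty$. Fix $T\geq T_0$ and apply (9) from $T+iq$ to $m_1-2|\delta_1|$. At the latter point $X$ is within $o(1)$ of $\Lambda$. On the limit surface of the core we obtain
$$\operatorname{dist}\big(X(T+iq_\infty),\Lambda_\infty\big)\le C/T .$$

The two points over $T+iq_\infty$ lie on different ends and have images $(\pm X,T)$. Letting $T\to\infty$, we see that these two ends are at distance zero. This contradicts Lemma 2 and (F3). ∎

**Corollary 6.** *The map $\theta:Z\to(0,\pi)$ is proper.*

*Proof.* Suppose $\theta_n$ converges in $(0,\pi)$. Every planar frame then has $\Lambda_\infty=0$, so the core is cylindrical. By Proposition 5, the marked points converge to distinct points of the cylinder, and the limit surface is embedded.

The images of the $p_j$ lie on one vertical line, so their limit heights are distinct. On an even level, (2) gives $X_j(\zeta+2\pi i)=X_j(\zeta)\pm\omega_+$, so the equation $F_j=0$ bounds $\tau_j$. On odd levels $\tau_j$ lies in a circle. Hence a subsequence converges in $Z$. ∎

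## 5. The right-angled case

Consider the involution $\iota(t,\tau,\sigma)=(t,-\tau,2\pi-\sigma)$ of $\mathcal P$. It sends $\theta$ to $\pi-\theta$ and replaces $R(\zeta)$ by $-\overline{R(\bar\zeta)}$. So it replaces the surface by a mirror image, and it preserves $Z$. Moreover
$$F_j\circ\iota=\pm i\,\overline{F_j}, \tag{10}$$
with a constant sign for each $j$.

The fixed points of $\iota$ have $\sigma=\pi$, with $\tau_j=0$ on even levels and $\tau_j\in\{0,2\pi\}$ on odd levels. At such a point put $w=\tanh(\zeta/2)$, $x_j=\tanh(t_j/2)$ and $x_{-j}=-x_j$. Then $R=i\,r(w)$, where
$$r(w)=w^{\varepsilon_0}\prod_{j=1}^g\Big(\frac{w^2-x_j^2}{1-x_j^2}\Big)^{\varepsilon_j}. \tag{11}$$
The zeros and poles of $r$ interlace. The function $r$ is odd, satisfies $r(1)=1$, increases between its poles, and maps the upper half-plane to itself.

Let $\Delta=\{0<x_1<\dots<x_g<1\}$ be the component of the fixed set on which all $\tau_j=0$. Put $I_j=(x_{j-1},x_j)$. By (1), on $\Delta$ the function $F_j$ is a nonzero constant multiple of
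$$\Phi_j=\int_{I_j}\big(|r|^{1/2}-|r|^{-1/2}\big)\frac{dw}{1-w^2}.$$

**Lemma 7.** *The fixed points of $\iota$ in $Z$ are exactly the zeros of $\Phi$ in $\Delta$.*

*Proof.* Suppose a fixed point in $Z$ has $\tau_j=2\pi$. Normalize $X_j(p_{j-1})=X_j(p_j)=0$. By (2), $X_j(p_j-2\pi i)=\omega$.

The function $G$ has constant argument on the segment from $p_{j-1}$ to $p_j-2\pi i$. So $X_j$ moves along a line and equals $\omega/2$ at an interior point. There $X\equiv-X$ modulo the lattice, which contradicts embeddedness.

Conversely, let $\Phi=0$. Rotate by $-\pi/4$, so that $G^2=r$ and the lattice is $2\pi(\mathbb Z+i\mathbb Z)$. On $Q=\{0\le s\le\pi\}$ choose $0\le\varphi\le\pi/2$. Put $Y_1=-\operatorname{Re}X$ and $Y_2=\operatorname{Im}X$. By (1), both increase strictly with $s$, so $f$ is injective on $Q$.

We have $X(p_j)=0$ for all $j$. Formula (1) and the monotonicity of $r$ then give the following boundary behavior.

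* On $s=0$ where $r>0$, we have $Y_2=0$ and $Y_1>0$.
* On $s=0$ where $r<0$, we have $Y_1=0$ and $Y_2>0$.
* On $s=\pi$ with $t>0$, where $r>1$, we have $Y_2=Y_2(v)$ and $Y_1<Y_1(v)$.
* On $s=\pi$ with $t<0$, where $r<-1$, we have $Y_1=Y_1(v)$ and $Y_2<Y_2(v)$.

Letting $t\to\pm\infty$ gives $Y_1(v)=Y_2(v)=\pi$. Thus $f$ embeds $Q$ in the prism $[0,\pi]^2\times\mathbb R$. The interior goes to the interior, and the open boundary arcs between marked points go to open faces.

The surface $\Sigma$ is the union of the four images of $Q$ under the group generated by $(\zeta,G)\mapsto(\bar\zeta,\pm\bar G)$. This group acts on the target by $X\mapsto\pm\bar X$, and each orbit meets the prism exactly once. By the list above, each point of $Q$ has the same stabilizer as its image. Hence $f$ is injective. ∎

To compute the degree of $\Phi$, write $r=A/B$ with coprime polynomials satisfying
$$\deg A=g+1,\qquad\deg B=g,\qquad A(1)=B(1)=1.$$
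Let $c_j$ be the zero of $(AB)'$ in $I_j$. It satisfies
$$\sum_{|i|\le g}\frac1{c_j-x_i}=0, \tag{12}$$
so it divides $I_j$ in a ratio between $1/(2g)$ and $2g$. Define
$$\Psi_j=\log|r(c_j)| .$$

**Lemma 8.** *The map $\Psi:\Delta\to\mathbb R^g$ has exactly one zero, and this zero is nondegenerate.*

*Proof.* Put $\nu=g+1$. Comparing zeros, we see that $\Psi=0$ if and only if
$$A^2-B^2=k(w^2-1)(AB)' \tag{13}$$
for some constant $k$. Rewrite this as
$$A\,\big(A-k(w^2-1)B'\big)=B\,\big(B+k(w^2-1)A'\big).$$
By coprimality, the two brackets equal $\ell B$ and $\ell A$ for a polynomial $\ell$ of degree at most one. By parity $\ell$ is odd, and $\ell(1)=1$, so $\ell=w$. Leading coefficients give $k\nu=1$. Hence
$$(1-w^2)A'=\nu(B-wA),\qquad(1-w^2)B'=\nu(wB-A). \tag{14}$$

Eliminating $B$ gives Legendre's equation $((1-w^2)A')'+\nu(\nu+1)A=0$. So $A=P_\nu$ and $B=P_{\nu-1}$. Conversely, these Legendre polynomials satisfy (14), hence (13), and their zeros interlace in $(-1,1)$.

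A vector in the kernel of $d\Psi$ gives a solution of (13) over the ring $\mathbb R[\epsilon]/(\epsilon^2)$. Over this ring $A$ and $B$ still generate the unit ideal and have invertible leading coefficients, so the same derivation applies. The variation $\dot A$ is then a polynomial solution of Legendre's equation with $\dot A(1)=0$. Thus $\dot A=0$, and (14) gives $\dot B=0$. ∎

**Lemma 9.** *The set $\{x\in\Delta:\ \Phi_j\Psi_j\le0\text{ for all }j\}$ is compact.*

*Proof.* Take a sequence in this set converging in $\overline\Delta$. Let $m\geq0$ be the largest index with $\lim x_m<1$.

Let $r_k$ be the product (11) truncated at $j=k$. If $\varepsilon_k=1$, the partial fraction expansion shows that $r_k$ is increasing and concave on $[x_k,1]$. So on that interval
$$\frac{w-x_k}{1-x_k}\le r_k(w)\le1. \tag{15}$$
A consecutive pole and zero $0<b<a$ contribute to $r$ the factor
$$\frac{1-b^2}{1-a^2}\cdot\frac{a^2-w^2}{b^2-w^2}.$$
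Both fractions exceed $1$ for $0\le w<b$.

*Case 1: $g-m$ is odd.* Let $(b,a)=I_{m+1}$. On this interval
$$|r|\ge\frac{a-w}{2(1-a)}.$$
This follows from (15) for $r_{m-1}$, or directly from (11) if $m=0$. Since $a\to1$ and $b$ stays away from $1$, we get $\Psi_{m+1}\to+\infty$.

In $\Phi_{m+1}$, the integral of $|r|^{1/2}$ tends to infinity, while that of $|r|^{-1/2}$ is at most $\sqrt2\,\pi$. So $\Phi_{m+1}\Psi_{m+1}>0$, a contradiction.

*Case 2: $g-m$ is even and positive.* Group $x_{m+1},\dots,x_g$ into consecutive pairs $b_i<a_i$, and write $(b,a)$ for the first pair. Put
$$\delta=1-b,\qquad \ell_i=\log\frac{1-b_i^2}{1-a_i^2},\qquad\ell=\sum_i\ell_i .$$

We first show that $\ell=O(\delta)$. In the variable $y=-\log(1-w^2)$, inequality (15) gives on $(b,a)$
$$|r|\ge(1-C\delta)\,e^{\ell}\,\frac{a^2-w^2}{w^2-b^2}\ge(1-C\delta)\,e^{\ell/2}\,V,\qquad V=\frac{\sinh\frac12(y(a)-y)}{\sinh\frac12(y-y(b))}.$$
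The function $V^{1/2}-V^{-1/2}$ is odd about the midpoint in $y$ and positive on the left half. The measure $dw/(1-w^2)=dy/(2w)$ has decreasing density. So $\Phi_{m+2}>0$ whenever $(1-C\delta)e^{\ell/2}\ge1$.

For $c=c_{m+2}$, equation (12) gives $1/(c-b)\ge1/(a-c)-C$. Hence $(a-c)/(c-b)\ge1-C\delta$, and so $|r(c)|\ge(1-C\delta)^2e^\ell$. If $\ell/\delta$ were large, both $\Phi_{m+2}$ and $\Psi_{m+2}$ would be positive. Thus $\ell=O(\delta)$.

It follows that $\sum(a_i^2-b_i^2)\le2\delta\ell=O(\delta^2)$. For $0\le w<b$, sliding the intervals $[b_i^2,a_i^2]$ to the left until they are adjacent increases the product $\prod(a_i^2-w^2)/(b_i^2-w^2)$ and makes it telescope. So on $I_{m+1}=(x_m,b)$,
$$1\le\frac r{r_m}\le(1+C\delta)\Big(1+\frac{C\delta^2}{b-w}\Big).$$
Since $r_m\le1$, the positive part of the integrand of $\Phi_{m+1}$ contributes at most
$$C\delta\log\frac1\delta+\frac C\delta\int_0^1\Big(\sqrt{1+C\delta^2/z}-1\Big)dz=O\Big(\delta\log\frac1\delta\Big).$$

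On compact subsets of $(\lim x_m,1)$, the function $r$ converges to $\lim r_m$. This limit is an odd rational function with value $1$ at $1$, so it is nonconstant. It is therefore strictly less than $1$ on that interval. Thus $\Phi_{m+1}$ and $\Psi_{m+1}$ are both eventually negative, a contradiction.

*Case 3: $m=g$.* Away from the limits of the $x_j$, the function $r$ converges to an odd rational function $r_\infty$ with $r_\infty(1)=1$. This function is strictly increasing between its poles. By symmetry, the sign condition holds on all $2g$ intervals between consecutive points $x_{-g},\dots,x_g$.

Suppose a maximal cluster of at least two consecutive points collapses to a point $x^*$.

If the cluster has odd size, let $I$ be its longest interval. Since zeros and poles alternate, on $I$ we have $|r|=|I|^{\pm1}\psi$, where
$$\psi,\ \psi^{-1}\le C|I|/\operatorname{dist}(w,\partial I).$$
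As $|I|\to0$, the corresponding $\Phi$ and $\Psi$ eventually have the same strict sign. This is a contradiction.

If the cluster has even size, $r_\infty(x^*)$ is finite and nonzero. The limits of the $x_j$ divide $[-1,1]$ into intervals, and $|r_\infty|$ is strictly monotone on the union of the two that meet at $x^*$.

However, each of these two intervals contains a point other than $x^*$ where $|r_\infty|=1$. For an interval ending at $\pm1$, take that endpoint. On any other interval $\log|r_\infty|$ must vanish somewhere, since otherwise $\Phi$ and $\Psi$ would eventually have the same strict sign. Here we may pass to the limit in $\Phi$ because $|r|^{\pm1/2}\le C\operatorname{dist}(w,\partial I)^{-1/2}$ on each interval $I$. This contradicts monotonicity.

So the limit lies in $\Delta$. ∎

All zeros of the linear homotopy between $\Phi$ and $\Psi$ lie in the compact set of Lemma 9. By Lemma 8, **$\Phi$ has odd degree on $\Delta$.**

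## 6. Proofs of the theorems

Consider a smooth map from a $d$-manifold to $\mathbb R^d$, and a compact, relatively open subset of its zero set. The *mod 2 degree* on that subset is the parity of the number of nearby zeros of a small generic perturbation. It is additive and homotopy invariant.

### Proof of Theorem A

The set $Z$ is open in a real analytic set, so it is locally path-connected. Its components are therefore open, closed and path-connected.

By Lemmas 7 and 9, the zeros of $\Phi$ lie in finitely many components of $Z$. Choose a component $\mathcal S_g$ on whose intersection with $\Delta$ the degree of $\Phi$ is odd. This component contains a fixed point of $\iota$, so it is $\iota$-invariant. The proof of Lemma 7 shows that it satisfies (3).

By Corollary 6, $\theta$ is proper on $\mathcal S_g$. For $\theta_0\in(0,\pi)$, restrict $F$ to the $2g$-manifold $\{\theta=\theta_0\}$. Its mod 2 degree on $\mathcal S_g\cap\{\theta=\theta_0\}$ is defined and independent of $\theta_0$. We compute it at $\theta_0=\pi/2$.

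By (10), $F$ intertwines $\iota$ with a real linear involution of $\mathbb C^g$. The fixed sets in source and target both have dimension $g$. Perturb $F$ equivariantly in three steps.

1. Make its restriction to the fixed set transverse to zero.
2. At each fixed zero the derivative splits into two square blocks. Make the normal block invertible.
3. The remaining zeros lie where $\iota$ acts freely. Make them transverse.

The non-fixed zeros come in pairs. By Lemma 7 and the choice of $\mathcal S_g$, the number of fixed zeros is odd. So the degree is odd for every $\theta_0$, and $\theta$ is surjective. This proves (2).

The genus and the ends are given by Lemma 1. The lift $M\subset\mathbb R^3$ is connected because the periods around the ends generate $\Lambda_\theta$.

A translation of $M$ preserves the finite set of heights at which the normal is vertical, so it is horizontal. It permutes the points with vertical normal at the top height $t_g$, and these form a single $\Lambda_\theta$-orbit. So the translation group is exactly $\Lambda_\theta$. ∎

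### Proof of Theorem B

By Lemma 3 the core is planar, and by Proposition 5 it contains all $2g+2$ marked points. By Lemmas 2 and 3, its limit is a properly embedded surface of genus $g$ with two ends in $(\mathbb C/\Lambda_\infty)\times\mathbb R$. Let $H$ be its lift to $\mathbb R^3$. We use the scaling of Section 4, so $L\to\infty$.

*Convergence.* Consider points $\zeta$ with $t$ bounded, $|s|\le L/2$ and $|s|\to\infty$. There $X=\pm i\gamma s+o(|s|)$. Projecting onto $e$ as in (4) shows that $\operatorname{dist}(X,\Lambda)\to\infty$. So only the core contributes to the limit on compact sets. The convergence is therefore smooth and of multiplicity one.

*The lattice and the lines.* Of the two orthogonal vectors $\alpha,\beta$ from Lemma 1, one comes from the bounded segment between $p_0$ and $v$. It converges to a nonzero vector, which we call $\beta$. The length of the other tends to infinity. Hence $\Lambda_\infty=2\beta\mathbb Z$.

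The limit heights of the $p_j$ are distinct, because these points lie on one vertical line in the quotient. As in Theorem A, it follows that $2\beta\mathbb Z$ is the full translation group.

The segment from $p_0$ to $v$ maps into the line $\mathbb R\beta$. The two complementary rays of the imaginary axis map into horizontal lines orthogonal to it. So $H$ contains $\mathbb R\beta$ and the horizontal lines orthogonal to it through the points of $\mathbb Z\beta$.

*The ends.* Rotate so that $\beta>0$, and write $X=y+ix$. The coordinate $y$ is constant on the two rays, so by (1) $G$ is real there. On the end where $G(\infty)=1$ we therefore have
$$\tfrac12(G-G^{-1})=-\frac{ib}\xi+O(\xi^{-2}),\qquad\tfrac12(G+G^{-1})=1+O(\xi^{-2}),$$
with $b$ real. Integration gives
$$y=b\arg\xi+c+O(|\xi|^{-1}),\qquad t+ix=\xi+O(1).$$

It remains to determine $b$ and $c$. By (2), before passing to the limit, the monodromy of $X$ in $\{t>0\}$ consists of maps $X\mapsto\pm X+k\omega_+$ with $k\in\mathbb Z$. Since $|\omega_+|=L\to\infty$, the limit monodromy in the right half-plane is only $X\mapsto\pm X$.

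Continuing $y$ along a large semicircle in that half-plane thus takes the value $0$ on the ray from $p_0$ to the value $\pm\beta$ on the ray from $v$. Hence $\pi|b|=\beta\ne0$ and $c=\pm\pi b/2$.

The other end is the image of this one under $(x,y,t)\mapsto(-x,-y,t)$. So the two ends are asymptotic to the multigraphs
$$y=b\,\big(\arg(t+ix)\pm\pi/2\big).$$
These are the two halves of one helicoid with axis $\mathbb R\beta$. Its full turn has length $2\pi|b|=2\beta$, the period of $H$. ∎

## References

[BR] F. Baginski and V. Ramos Batista, *Solving period problems for minimal surfaces with the support function*, Adv. Appl. Math. Sci. (2011).

[D] C. Douglas, *Genus one Scherk surfaces and their limits*, J. Differential Geom. 96 (2014).

[FS] D. Fischer-Colbrie and R. Schoen, *The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature*, Comm. Pure Appl. Math. 33 (1980).

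[HKW] D. Hoffman, H. Karcher and F. Wei, *The singly periodic genus-one helicoid*, Comment. Math. Helv. 74 (1999).

[HM] D. Hoffman and W. H. Meeks III, *The strong halfspace theorem for minimal surfaces*, Invent. Math. 101 (1990).

[HTW] D. Hoffman, M. Traizet and B. White, *Helicoidal minimal surfaces of prescribed genus*, Acta Math. 216 (2016).

[HW] D. Hoffman and B. White, *Genus-one helicoids from a variational point of view*, Comment. Math. Helv. 83 (2008).

[MR1] W. H. Meeks III and H. Rosenberg, *The global theory of doubly periodic minimal surfaces*, Invent. Math. 97 (1989).

[MR2] W. H. Meeks III and H. Rosenberg, *The maximum principle at infinity for minimal surfaces in flat three manifolds*, Comment. Math. Helv. 65 (1990).

[MR3] W. H. Meeks III and H. Rosenberg, *The geometry of periodic minimal surfaces*, Comment. Math. Helv. 68 (1993).

[MS] D. McDuff and D. Salamon, *J-holomorphic Curves and Symplectic Topology*, AMS Colloquium Publications 52.

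[PRT] J. Pérez, M. M. Rodríguez and M. Traizet, *The classification of doubly periodic minimal tori with parallel ends*, J. Differential Geom. 69 (2005).

[Ro] H. Rosenberg, *Intersection of minimal surfaces of bounded curvature*, Bull. Sci. Math. 125 (2001).

[S] R. Schoen, *Uniqueness, symmetry, and embeddedness of minimal surfaces*, J. Differential Geom. 18 (1983).

[TW] M. Traizet and M. Weber, *Hermite polynomials and helicoidal minimal surfaces*, Invent. Math. 161 (2005).

[WHW] M. Weber, D. Hoffman and M. Wolf, *An embedded genus-one helicoid*, Ann. of Math. 169 (2009).

[WW] M. Weber and M. Wolf, *Handle addition for doubly-periodic Scherk surfaces*, J. Reine Angew. Math. 670 (2012); arXiv:1007.5478.
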